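\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\e{\varepsilon}
\def\HH{\mathbb{H}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cO{\mathcal{O}}
\def\cQ{\mathcal{Q}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title{The Sharp Range of Resolvent Estimates for the Stokes Operator\\ in Higher-Dimensional Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a bounded Lipschitz domain $\Omega$ in $\R^d$, $d\ge 4$, we prove the resolvent estimate for the Stokes operator in $L^p_\sigma(\Omega)$ when
$$\max\Big\{\frac32,\frac{2d}{d+3}\Big\}-\e<p<\frac{2d}{d-3}+\e,$$
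and we show that neither endpoint can be improved. In particular, the $L^\infty$ estimate obtained by Z.~Shen for $d=3$ fails in every higher dimension, and so does the Agmon--Miranda maximum principle for the stationary Stokes equations. If $\Omega$ is convex, the resolvent estimate holds for all $1<p\le\infty$.

\medskip
\noindent{\it MR (2020) Subject Classification}: 35Q30.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^d$ be a bounded Lipschitz domain. We study the Dirichlet problem
\begin{equation}\label{eq}
\left\{\begin{aligned}
-\Delta u+\nabla\phi+\lambda u&=F&&\text{in }\Omega,\\
\dv u&=0&&\text{in }\Omega,\\
u&=0&&\text{on }\partial\Omega,
\end{aligned}\right.
\end{equation}
with $\lambda$ in the sector $\Sigma_\theta=\{z\ne0:|\arg z|<\pi-\theta\}$, $0<\theta<\pi/2$. Denote by $L^p_\sigma(\Omega)$ the space of $F\in L^p(\Omega;\C^d)$ such that $\int_\Omega F\cdot\nabla\varphi=0$ for all $\varphi\in C_0^\infty(\R^d)$, and by $C^\infty_{0,\sigma}(\Omega)$ the space of divergence-free test fields. Put
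$$
p_d=\max\Big\{\frac32,\ \frac{2d}{d+3}\Big\}.
$$
Our main results are the next two theorems.

\begin{thm}\label{main-1}
Let $\Omega$ be a bounded Lipschitz domain in $\R^d$, $d\ge4$, and let $\lambda\in\Sigma_\theta$. There is $\e>0$, depending on $\Omega$, such that if
\begin{equation}\label{range}
p_d-\e<p<\frac{2d}{d-3}+\e
\end{equation}
and $F\in L^2_\sigma(\Omega)\cap L^p_\sigma(\Omega)$, then the weak solution $u\in H^1_0(\Omega;\C^d)$ of \eqref{eq} satisfies
\begin{equation}\label{est}
|\lambda|\,\|u\|_{L^p(\Omega)}\le C\|F\|_{L^p(\Omega)},
\end{equation}
with $C=C(\theta,p,\Omega)$. If $\Omega$ is convex, \eqref{est} holds for $1<p\le\infty$.
\end{thm}

\begin{thm}\label{main-2}
Let $d\ge4$, and suppose that $1<p<p_d$ or $\frac{2d}{d-3}<p\le\infty$. There is a bounded Lipschitz domain $\Omega\subset\R^d$ in which, for every $\theta$, no constant $C$ makes \eqref{est} true for all $\lambda\in\Sigma_\theta$ and $F\in C^\infty_{0,\sigma}(\Omega)$. When $p>\frac{2d}{d-3}$, there is also $F\in C^\infty_{0,\sigma}(\Omega)$ for which the weak solution of \eqref{eq} with $\lambda=0$ is not in $L^p(\Omega)$.
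\end{thm}

\begin{cor}
Let $d\ge4$ and $1<p<\infty$. The Stokes semigroup is bounded and analytic on $L^p_\sigma(\Omega)$ for every bounded Lipschitz domain $\Omega\subset\R^d$ if and only if $p_d\le p\le\frac{2d}{d-3}$.
\end{cor}

In smooth domains \eqref{est} is classical for $1<p<\infty$ (see, for example, \cite{Giga}), and the case $p=\infty$ is due to K.~Abe, Y.~Giga and M.~Hieber \cite{AG,AGH}. For Lipschitz domains and $d\ge3$, Z.~Shen \cite{Shen12} proved \eqref{est} when
\begin{equation}\label{old}
\frac{2d}{d+1}-\e<p<\frac{2d}{d-1}+\e .
\end{equation}
J.~Geng and Shen \cite{GS} treated $p=\infty$ in $C^1$ domains and in planar Lipschitz domains. Shen \cite{Shen26} then found the sharp range $\frac32-\e<p\le\infty$ for Lipschitz domains in $\R^3$, and the range $1<p\le\infty$ for convex domains in $\R^3$. He noted there that \eqref{old} was still the best result for $d\ge4$, and that the sharp range was open. Theorems \ref{main-1} and \ref{main-2} settle this question. For $d=4$, the interval $[8/5,8/3]$ given by \eqref{old} is replaced by the optimal interval $[3/2,8]$.

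Theorem \ref{main-2} also bears on the stationary equations. M.~Dindo\v{s} and V.~Maz'ya \cite{DM} proved the maximum principle, in any dimension, for domains with a conical point, and suggested that it should hold in all Lipschitz domains. This is false for each $d\ge4$; see Remark \ref{re-D}.

The proof of Theorem \ref{main-1} takes from \cite{AGH,GS,Shen26} the idea of localizing at the scale $N|\lambda|^{-1/2}$, estimating the pressure through a Neumann problem, and absorbing the errors for large $N$. Those papers work in $L^q$ with $q>d$, and the necessary estimates are not available in Lipschitz domains when $d\ge4$. We carry out the absorption for $L^2$ averages instead. This shows, in any dimension, that the $L^2$ averages of $\lambda u$ at the scale $|\lambda|^{-1/2}$ are bounded by $C\|F\|_\infty$ (Theorem \ref{thm-av}). The upper limit in \eqref{range} then comes only from the local regularity of stationary solutions.

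Most of the paper is devoted to Theorem \ref{main-2}. Let $n=d-1$. In Section \ref{sec-ob} we construct an obstacle in $\R^n$ which, when placed in a flow of unit speed, produces a speed of nearly $s^{1-n/2}$ in a ball of radius $s$. This is the largest speed the energy inequality permits. The obstacle is a thin hollow tree whose leaves, of size $r$, are spread along a set of codimension two. Since its capacity is small at each scale, the flow reaches the leaves and creates a pressure of nearly $1/r$ there. Fluid enters through holes in the leaves, runs along the branches, and exits through a single hole at the root. In Section \ref{sec-ss} we nest copies of this obstacle to obtain a self-similar solution, and we show that its singularity survives when the cylinder over the resulting domain is approximated by Lipschitz graph domains in $\R^d$. For $4\le d\le 8$, the lower endpoint $3/2$ comes from an example in \cite{Shen26}.

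We close the introduction with some conventions. We write $\delta(x)=\dist(x,\partial\Omega)$ and $B_r=B(0,r)$, and functions on $\Omega$ are extended by zero. A \emph{Stokes flow} in an open set is a divergence-free field $u\in H^1_{\rm loc}$ with $\Delta u=\nabla\phi$ for some $\phi$. We fix a small $r_0>0$ such that, for $x\in\overline\Omega$ and $r\le4r_0$, there is a domain $D$ with $B(x,r)\cap\Omega\subset D\subset B(x,Cr)\cap\Omega$ for which $r^{-1}D$ has Lipschitz character bounded in terms of $\Omega$. Local inequalities are obtained on such domains.

A bounded domain $D$ is a \emph{John domain} if each point can be joined to a fixed center by a curve whose distance to $\partial D$, after arclength $l$, is at least $cl$. In this case, for each $g\in L^2(D)$ of mean zero,
\begin{equation}\label{Bog}
\text{there is } w\in H^1_0(D)\text{ with }\dv w=g\text{ and }\|\nabla w\|_2\le C\|g\|_2,
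\end{equation}
where $C$ depends only on $c$ and the dimension \cite{ADM,DRS}. Two standard consequences are Ne\v{c}as' inequality $\|\phi-\fint_D\phi\|_2\le C\|\nabla\phi\|_{H^{-1}}$ and the density of $C^\infty_{0,\sigma}(D)$ among the divergence-free fields in $H^1_0(D)$. For standard facts on Stokes flows we refer to \cite{Galdi}.

\section{Estimates for the pressure and for local averages}

We begin with a Neumann problem. Let $x_0\in\overline\Omega$ and $0<R\le r_0$, and let $g\in L^2(\Omega)$ have mean zero and support in $B(x_0,2R)$. Let $\xi\in H^1(\Omega)$ solve $\Delta\xi=g$ in $\Omega$ with $\partial\xi/\partial n=0$ on $\partial\Omega$. Put $R_j=2^jR$ and
$$A_j=\{x\in\Omega:\ R_{j-1}\le R+|x-x_0|\le R_{j+2}\},\qquad j\ge0.$$

\begin{lemma}\label{lem-N}
There are $\alpha,C>0$, depending only on $\Omega$, such that for $0<\tau\le\infty$,
\begin{equation}\label{N-0}
\|\nabla\xi\|_{L^2(A_j\cap\{\delta<\tau\})}\le C2^{-j\alpha}\min\{\tau,R_j\}^{\frac12}R_j^{\frac{1-d}2}R^{\frac d2}\|g\|_2 .
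\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega^\rho=\{x\in\Omega:R+|x-x_0|\ge\rho\}$. We first show that
\begin{equation}\label{N-1}
\|\nabla\xi\|_{L^2(\Omega^\rho)}\le C(R/\rho)^\alpha\rho^{1-\frac d2}R^{\frac d2}\|g\|_2\qquad\text{for }\rho\ge R/4.
\end{equation}
For $\rho\le CR$ this is the bound $\|\nabla\xi\|_2\le CR\|g\|_2$, which follows from Poincar\'e's inequality. For larger $\rho$, take $h\in L^2(\Omega^\rho;\C^d)$ and let $\nabla\chi$ be its orthogonal projection onto $\nabla H^1(\Omega)$. In $B(x_0,\rho/2)\cap\Omega$ the function $\chi$ is harmonic, with zero Neumann data on $\partial\Omega$. By the De Giorgi--Nash estimate, applied after flattening and reflection, its oscillation on $B(x_0,2R)\cap\Omega$ is at most $C(R/\rho)^\alpha\rho^{1-d/2}\|h\|_2$. Since $\int h\cdot\nabla\xi=-\int g\chi$ and $\int g=0$, we obtain \eqref{N-1}.

Next, in a Lipschitz domain $D$ of unit size,
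$$
\int_{\{x\in D:\ \dist(x,\partial D)<\tau\}}|\nabla w|^2\le C\tau\Big\{\|\Delta w\|_{L^2(D)}^2+\|\partial w/\partial n\|_{L^2(\partial D)}^2\Big\}.
$$
For harmonic $w$ this follows from the $L^2$ estimate of Jerison and Kenig \cite{JK} for the nontangential maximal function of $\nabla w$. The general case follows by subtracting the Newtonian potential of $\Delta w$, which lies in $H^2$. We apply the inequality to a cut-off function times $\xi$ minus its local mean. After rescaling, this gives
$$
\int_{B(y,\rho)\cap\{\delta<\tau\}}|\nabla\xi|^2\le\frac{C\tau}{\rho}\int_{B(y,C\rho)}\big(|\nabla\xi|^2+\rho^2|g|^2\big)
$$
for $y\in\partial\Omega$ and $\rho\le r_0$. If $\tau/R_j$ is small, we cover $A_j\cap\{\delta<\tau\}$ by a bounded number of such balls with $\rho=cR_j$ and use \eqref{N-1}; the term with $g$ occurs only for bounded $j$. If $\tau/R_j$ is not small, \eqref{N-0} is contained in \eqref{N-1}.
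\end{proof}

For a weak solution $(u,\phi)$ of \eqref{eq} we set
$$
t=\min\{|\lambda|^{-1/2},r_0\},\qquad m=|\nabla u|+t^{-1}|u|+t|F| .
$$
With this notation the energy estimate reads
\begin{equation}\label{energy}
\|m\|_2\le Ct\|F\|_2 .
\end{equation}

\begin{lemma}\label{lem-P}
Let $F\in L^\infty_\sigma(\Omega)$ and $R=Nt\le r_0$, where $N\ge N_0(\Omega)$. Put
$$\cA=\sup_{x\in\overline\Omega}\Big(\fint_{B(x,R)}m^2\Big)^{1/2}.$$
Then, for $g$ as above,
\begin{equation}\label{P-0}
\Big|\int_\Omega\phi g\Big|\le CN^{\frac12}\cA R^{\frac d2}\|g\|_2,
\end{equation}
where $C$ depends only on $\Omega$.
\end{lemma}

\begin{proof}
Choose balls $B_i=B(y_i,4t)$ with $y_i\in\partial\Omega$ and bounded overlap, and functions $\zeta_i\in C_0^\infty(B_i)$ with $|\zeta_i|+t|\nabla\zeta_i|\le C$, so that $\eta=1-\sum\zeta_i$ vanishes where $\delta<t$. Then
$$g=\dv(\eta\nabla\xi)+\sum_ig_i,\qquad g_i=\zeta_ig+\nabla\zeta_i\cdot\nabla\xi,$$
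and $\int_\Omega g_i=0$ by the Neumann condition. We test \eqref{eq} with $\eta\nabla\xi\in H^1_0(\Omega)$. Since $\lambda u-F\in L^2_\sigma(\Omega)$ is orthogonal to gradients,
$$
\int\phi g=\sum_i\int(\phi-c_i)g_i+\int\nabla u:\nabla(\eta\nabla\xi)-\int(1-\eta)(\lambda u-F)\cdot\nabla\xi
$$
for any constants $c_i$. By Ne\v{c}as' inequality we may arrange that $\|\phi-c_i\|_{L^2(B_i\cap\Omega)}\le C\|m\|_{L^2(CB_i)}$.

To handle $\eta\nabla^2\xi$, take balls of the form $B(x,\frac14\min\{\delta(x),R+|x-x_0|\})$, with $\delta(x)\ge t$ and bounded overlap, whose halves cover $\{\delta\ge t\}$. Using the interior $H^2$ estimate on each of them, we arrive at
\begin{equation}\label{P-1}
\Big|\int\phi g\Big|\le C\sum_B\|m\|_{L^2(B)}\Big\{\|g\|_{L^2(B)}+r_B^{-1}\|\nabla\xi\|_{L^2(B)}\Big\}.
\end{equation}
Here $B$ runs over these balls and the balls $CB_i$, and $r_B$ is the radius of $B$.

The balls that meet the support of $g$ lie in $B(x_0,CR)$, so the terms with $g$ contribute at most $C\cA R^{d/2}\|g\|_2$. For the other terms, fix $j\ge0$ and $\tau=2^kt\le CR_j$, $k\ge0$. Let $U$ be the union of the sets $B\cap\Omega$ for which $r_B\approx\tau$ and the center $x$ satisfies $R_j\le R+|x-x_0|<R_{j+1}$. Then $U\subset A_j$, and $U\subset\{\delta<C\tau\}$ unless $\tau\approx R_j$. In both cases $U$ is covered by $C(\tau+R)R_j^{d-1}R^{-d}$ balls of radius $R$. Hence $\|m\|_{L^2(U)}^2\le C\cA^2(\tau+R)R_j^{d-1}$, and Lemma \ref{lem-N} gives
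$$
\tau^{-1}\|m\|_{L^2(U)}\|\nabla\xi\|_{L^2(U)}\le C2^{-j\alpha}(1+R/\tau)^{\frac12}\cA R^{\frac d2}\|g\|_2 .
$$
The sum of $(1+R/\tau)^{1/2}$ over $k$ is at most $C(N^{1/2}+j)$. Summation in $j$ yields \eqref{P-0}.
\end{proof}

\begin{thm}\label{thm-av}
Let $\lambda\in\Sigma_\theta$ and $F\in L^\infty_\sigma(\Omega)$. Then
\begin{equation}\label{av}
\sup_{x\in\overline\Omega}\Big(\fint_{B(x,t)}m^2\Big)^{1/2}\le Ct\|F\|_\infty,
\end{equation}
where $C$ depends only on $\theta$ and $\Omega$.
\end{thm}

\begin{proof}
Suppose first that $R=Nt\le r_0$, so that $|\lambda|=t^{-2}$. Let $\chi\in C_0^\infty(B(x_0,2R))$ be real, with $\chi=1$ on $B(x_0,R)$ and $|\chi|+R|\nabla\chi|\le C$. Testing \eqref{eq} with $\chi^2\bar u$ gives
$$
\int\chi^2\big(|\nabla u|^2+\lambda|u|^2\big)=\int\chi^2F\cdot\bar u-\int\nabla u:(\bar u\otimes\nabla\chi^2)+\int\phi g,
$$
where $g=\dv(\chi^2\bar u)=\bar u\cdot\nabla\chi^2$. This function has mean zero, and $\|g\|_2\le CN^{-1}\cA R^{d/2}$. Since $\lambda\in\Sigma_\theta$, the modulus of the left side is at least $c\int\chi^2(|\nabla u|^2+t^{-2}|u|^2)$. By Lemma \ref{lem-P}, after taking the supremum over $x_0$,
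$$
\cA^2\le Ct^2\|F\|_\infty^2+Ct\|F\|_\infty\,\cA+CN^{-\frac12}\cA^2 .
$$
Here $C$ does not depend on $N$, and $\cA<\infty$ by \eqref{energy}. We fix $N$ large and conclude that $\cA\le Ct\|F\|_\infty$. The left side of \eqref{av} is at most $N^{d/2}\cA$. In the remaining case $t>r_0/N$, the estimate follows from \eqref{energy}.
\end{proof}

\section{Proof of Theorem \ref{main-1} for Lipschitz domains}\label{sec-L}

\begin{lemma}\label{lem-loc}
Let $d\ge4$. There is $\bar p>\frac{2d}{d-3}$, depending on $\Omega$, such that for any $F\in L^2(\Omega;\C^d)$ and $x\in\overline\Omega$,
\begin{equation}\label{loc}
\Big(\fint_{B(x,t)}|u|^{\bar p}\Big)^{1/\bar p}\le Ct\Big(\fint_{B(x,Ct)}m^2\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We use the following result \cite{GK,MW}; see also \cite[Lemma 2.2]{Shen26}. For a bounded Lipschitz domain $D$ there is $q\in(\frac{2d}{d-1},\frac{2d}{d-2})$, depending only on its Lipschitz character, such that a solution $w\in H^1_0(D)$ of $-\Delta w+\nabla\pi=f$, $\dv w=g$ satisfies
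$$\|\nabla w\|_q\le C\{\|f\|_{W^{-1,q}}+\|g\|_q\}.$$
Rescale so that $t=1$, and take $w=\chi u$ and $\pi=\chi(\phi-c)$, where $\chi$ is a cut-off function. By the inequalities of Ne\v{c}as and Sobolev, $\|f\|_2+\|g\|_q\le C\|m\|_{L^2(B(x,C))}$. Since $L^2\subset W^{-1,q}$, we obtain \eqref{loc} with $1/\bar p=1/q-1/d$.
\end{proof}

We also need Shen's interpolation theorem \cite[Theorem A.1]{Shen26}. It states that if a linear operator has norm at most $M$ from $L^2_\sigma(\Omega)$ to $L^2(\Omega)$ and from $L^\infty_\sigma(\Omega)$ to $L^\infty(\Omega)$, then it has norm at most $C(p,\Omega)M$ from $L^p_\sigma(\Omega)$ to $L^p(\Omega)$ for $2<p<\infty$.

Let $2\le p\le\bar p$. Divide $\Omega$ into measurable sets $P_i$ of diameter less than $t$ and measure at least $ct^d$. Given vector functions $h_i$ with $\fint_{P_i}|h_i|^2=1$, consider the linear operator
$$
F\mapsto\sum_i\mathbf 1_{P_i}\fint_{P_i}(t^{-1}u,\nabla u)\cdot h_i .
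$$
By \eqref{energy} and \eqref{av}, it satisfies the hypothesis of the interpolation theorem with $M=Ct$. Taking the supremum over the $h_i$, we find that
$$
\sum_i|P_i|\Big(\fint_{P_i}m^2\Big)^{p/2}\le Ct^p\|F\|_p^p\qquad\text{for }F\in L^p_\sigma(\Omega).
$$
Together with \eqref{loc} this gives $\|u\|_p\le Ct^2\|F\|_p$, and hence \eqref{est}.

For $p<2$ we argue by duality, as in \cite{Shen26}. Let $R_\lambda F$ denote the solution of \eqref{eq}, and let $\mathbb P$ be the Helmholtz projection. Then $\int R_\lambda F\cdot G=\int F\cdot R_\lambda\mathbb PG$. Thus \eqref{est} for $p'$ implies \eqref{est} for $p$, provided that $\mathbb P$ is bounded on $L^{p'}$. By \cite{FMM} this is the case for $2\le p'<3+\e$. Since $p_d'=\min\{3,\frac{2d}{d-3}\}$, the whole range \eqref{range} follows.

\section{Convex domains}

In this section $\Omega$ is bounded and convex. For $x_0\in\partial\Omega$ we write $E_v(r)=(\fint_{B(x_0,r)}|v|^2)^{1/2}$. We shall use the following consequence of \cite[Theorem 2.1]{DM}: in a cone whose complement has nonempty interior, there is no nonzero Stokes flow $|x|^zw(x/|x|)$ with $w\in H^1_0$ of the spherical section and $2-d\le\operatorname{Re}z\le0$.

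\begin{lemma}\label{lem-cx}
Let $R\le r_0$. Suppose that $v\in H^1(B(x_0,R))$ vanishes outside $\Omega$ and is a Stokes flow in $B(x_0,R)\cap\Omega$. Then $E_v(r)\le C(r/R)^\alpha E_v(R)$ for $0<r<R$, where $C,\alpha>0$ depend only on $\Omega$.
\end{lemma}

\begin{proof}
The convex sets $D_r=r^{-1}(\Omega-x_0)\cap B_1$ increase as $r$ decreases, and each contains a ball of fixed radius. As $x_0$ and $r\le r_0$ vary, they form a family with compact closure $\mathcal F$ in the Hausdorff distance. For $D\in\mathcal F$, let $X(D)$ be the space of $v\in L^2(B_1)\cap H^1_{\rm loc}(B_1)$ that vanish outside $D$ and are Stokes flows in $D$, with the $L^2$ norm. Caccioppoli's inequality holds uniformly on $\mathcal F$. Therefore, if $D_k\to D$, every bounded sequence $v_k\in X(D_k)$ has a subsequence converging in $L^2_{\rm loc}(B_1)$ to an element of $X(D)$.

Suppose that $D$ is conical. Then the dilations $T_av=v(a\,\cdot)$, $0<a<1$, form a continuous semigroup of compact operators on $X(D)$. The eigenspace of a nonzero eigenvalue of $T_{1/2}$ is finite-dimensional and invariant under all $T_a$. It therefore contains a homogeneous flow of some degree $z$, and the eigenvalue is $2^{-z}$. Finite energy gives $\operatorname{Re}z>1-d/2$, so $\operatorname{Re}z>0$ by \cite{DM}. Hence $T_{1/2}$ has spectral radius less than $1$, and $\|T_{1/2}^k\|<1/2$ for some $k$.

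By compactness there are $k_0$ and an open neighborhood $\mathcal U$ of the conical members of $\mathcal F$ with the following property: if $D_r\in\mathcal U$, then $E_v(2^{-k}r)\le\frac12E_v(r)$ for some $1\le k\le k_0$. The continuous function $D\mapsto|2D\cap B_1|-|D|$ is nonnegative on $\mathcal F$ and vanishes only at conical sets. Thus $|D_{r/2}|-|D_r|\ge c$ whenever $D_r\notin\mathcal U$. This can happen for only a bounded number of the radii $r=2^{-j}R$, and at these radii we use $E_v(r/2)\le2^{d/2}E_v(r)$. The lemma follows by iteration.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main-1} for convex domains]
Let $F\in L^\infty_\sigma(\Omega)$, $x_0\in\partial\Omega$ and $r\le t$. In $B(x_0,r)\cap\Omega$ write $u=v+w$, where $v$ is the Stokes flow with the same boundary values as $u$. By the energy estimate, $E_w(r)\le Cr^2\{\|F\|_\infty+t^{-2}E_u(r)\}$. Lemma \ref{lem-cx} then gives, for $0<a<1$,
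$$
E_u(ar)\le Ca^\alpha E_u(r)+C_ar^2\big\{\|F\|_\infty+t^{-2}E_u(r)\big\}.
$$
If we fix $a$ small, then $E_u(ar)\le\frac12E_u(r)+Ct^2\|F\|_\infty$ for $r\le ct$. In view of \eqref{av}, it follows that $E_u(r)\le Ct^2\|F\|_\infty$ for all $r\le t$. We combine this and \eqref{av} with the interior estimate
$$
|u(x)|\le C\Big(\fint_{B(x,r)}|u|^2\Big)^{1/2}+Cr^2\|F\|_\infty,\qquad r=\tfrac12\min\{\delta(x),t\},
$$
to obtain \eqref{est} for $p=\infty$. The interpolation theorem gives $2<p<\infty$. Since $\mathbb P$ is bounded on $L^p$ for all $1<p<\infty$ in a convex domain \cite{GS10}, the duality argument of Section \ref{sec-L} gives $1<p<2$.
\end{proof}

\section{Flow past a hollow tree}\label{sec-ob}

In this section we work with real fields in $\R^n$, $n\ge3$. For an open set $D$, let $\dot H^1_0(D)$ be the completion of $C_0^\infty(D)$ for the inner product $\langle u,v\rangle=\int\nabla u:\nabla v$. For a compact set $K$, let $V(K)$ be the closure of $C^\infty_{0,\sigma}(\R^n\setminus K)$ in $\dot H_0^1(\R^n)$. Given $e\in\R^n$, choose a smooth divergence-free field $w_e$ that vanishes on a ball containing $K$ and equals $e$ outside a larger ball. The \emph{flow past $K$}, denoted by $U^K_e$, is the element of $w_e+V(K)$ that is orthogonal to $V(K)$. It does not depend on the choice of $w_e$, and $\|\nabla U_e^K\|_2\le\|\nabla w_e\|_2$.

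\begin{thm}\label{thm-ob}
Let $n\ge3$ and $\e>0$. There exist arbitrarily small $s>0$ and compact sets $K\subset\{s<|x|<1\}$, each the closure of a smooth open set and with connected complement, such that
\begin{equation}\label{ob}
|U^K_{e_n}(0)|\ge s^{1-\frac n2+\e}.
\end{equation}
\end{thm}

\begin{proof}
Write $x=(y,z)\in\R^{n-1}\times\R$ and identify $\R^{n-1}$ with $\{z=0\}$. Let $\Delta(y,a)$ be the open disc in $\R^{n-1}$, let $B^-(y,a)=B(y,a)\cap\{z<0\}$, and put $\ell(y)=y_{n-1}$. We may assume that $\e$ is small. The construction depends on a small parameter $r=2^{-k}$, and $o(\cdot)$ refers to $r\to0$. The constants $c,C$ depend only on $n$, while $c_\e,C_\e$ may also depend on $\e$. There are five steps.

\medskip
Step 1. A flat tree.

To each dyadic subcube of $[0,1]^{n-2}$ with side length at least $r$, we attach the point of $\R^{n-2}\times\R$ formed by its center and its side length. Join the point of each cube to that of its parent by a segment, and call the resulting tree $\Gamma$. It has a root $y_0$ with $\ell(y_0)=1$, and $N=r^{2-n}$ leaves $y_1,\dots,y_N$, which are $r$-separated and satisfy $\ell(y_i)=r$. For $0<\beta<1/4$, let
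$$
E=\bigcup_{y\in\Gamma}\overline{\Delta(y,\beta\ell(y))}\subset\R^{n-1},
$$
and let $1-v$ be the capacitary potential of $E$ in $\R^n$. We claim that $\beta=\beta(n,\e)$ can be chosen so that
\begin{equation}\label{v-low}
v(y_i+re_n)\ge c_\e r^\e,\qquad1\le i\le N.
\end{equation}

Let $r\le\rho\le1$ and $E'=E\cap\overline{B(y_i,\rho)}$. For $0<a<1$, the part of $E'$ where $\ell\le a\rho$ is within distance $a\rho$ of an $(n-2)$-dimensional disc of radius $\rho$. The rest is within distance $C\beta\rho$ of at most $C(a)$ segments of length at most $C\rho$. Such discs and segments have zero capacity in $\R^n$. Choosing first $a$ and then $\beta$ small, we see that $\operatorname{cap}(E')\le\omega(\beta)\rho^{n-2}$, where $\omega(\beta)\to0$ as $\beta\to0$, uniformly in $i$, $r$ and $\rho$.

Let $h_1$ be the harmonic measure in $B(y_i,\rho)$ of the spherical cap where $z>\rho/2$, and let $h_2$ be the capacitary potential of $E'$. By Harnack's inequality on the cap and the maximum principle,
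$$v\ge c\,v(y_i+\rho e_n)(h_1-h_2)\qquad\text{in }B(y_i,\rho)\setminus E.$$
At the point $y_i+\kappa\rho e_n$, where $0<\kappa<1/2$, we have $h_1\ge c$ and $h_2\le C\kappa^{2-n}\omega(\beta)$. If $\beta$ is small in terms of $\kappa$, it follows that
$$v(y_i+\kappa\rho e_n)\ge c_0\,v(y_i+\rho e_n),$$
where $c_0$ depends only on $n$. We fix $\kappa$ with $\kappa^\e\le c_0$, and then fix $\beta$. Since $E$ lies in a fixed disc, $v(y_i+e_n)\ge c$. Iteration and Harnack's inequality give \eqref{v-low}.

The flow normal to a flat plate has a classical representation by a harmonic function (cf.\ \cite{Roscoe}):
$$
u^*=ve_n-z\nabla v,\qquad\phi^*=-2\partial_zv .
$$
One checks directly that $\dv u^*=0$ and $\Delta u^*=\nabla\phi^*$ outside $E$. Since $\int z^2|\nabla^2v|^2\le C\int|\nabla v|^2\le C$, the field $z\nabla v$ belongs to $\dot H^1_0(\{z\ne0\})$. Thus $u^*-w_{e_n}\in\dot H^1_0(\R^n\setminus E)$ and $\|\nabla u^*\|_2+\|\phi^*\|_2\le C$. On the lower side of any open disc contained in $E$ we have $u^*=0$ and $\partial_zu^*=-(\nabla_yv,0)=0$. Finally, $v$ is even in $z$, so \eqref{v-low} and Hopf's lemma in the ball $B(y_i-re_n,r)$ give
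\begin{equation}\label{Pi}
P_i:=\phi^*(y_i,0^-)\ge c_\e r^{\e-1},\qquad 1\le i\le N.
\end{equation}

\medskip
Step 2. Thickening the tree.

Put
$$
\tau=r^{2\e},\qquad g(y)=\tau\dist(y,\R^{n-1}\setminus E),\qquad\cO=\{(y,z):y\in E,\ 0\le z\le g(y)\},
$$
and let $u^0=U^{\cO}_{e_n}$. We normalize its pressure $\phi^0$ to be square integrable near infinity. Ne\v{c}as' inequality in the graph domains $\{z<0\}$ and $\{z>g(y)\}$ gives $\|\nabla u^0\|_2+\|\phi^0\|_2\le C$. We claim that
\begin{equation}\label{thick}
\|\nabla(u^0-u^*)\|_{L^2(\{z<0\})}+\|\phi^0-\phi^*\|_{L^2(\{z<0\})}\le C\tau .
\end{equation}

Define $\Theta(y,z)=(y,z+g(y))$ for $z>0$, and $\Theta(y,z)=(y,z)$ for $z\le0$. This is a volume-preserving, locally bi-Lipschitz map of $\R^n\setminus E$ onto $\R^n\setminus\cO$, and $|\nabla\Theta-I|\le\tau$. Let $U=u^0\circ\Theta-u^*\in\dot H^1_0(\R^n\setminus E)$ and $\pi=\phi^0\circ\Theta-\phi^*\in L^2$. A change of variables shows that $\|\dv U\|_2\le C\tau$ and
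$$
\Big|\langle U,\varphi\rangle-\int\pi\dv\varphi\Big|\le C\tau\|\nabla\varphi\|_2\qquad\text{for }\varphi\in\dot H^1_0(\R^n\setminus E).
$$
Ne\v{c}as' inequality in the two half-spaces gives $\|\pi\|_2\le C(\|\nabla U\|_2+\tau)$. The choice $\varphi=U$ gives $\|\nabla U\|_2^2\le C\tau(\|\nabla U\|_2+\|\pi\|_2)$. These two bounds imply \eqref{thick}.

\medskip
Step 3. Hollowing the tree and opening the holes.

A Stokes flow $(w,\pi)$ in $B^-(y,a)$ that vanishes on $\Delta(y,a)$ satisfies
\begin{equation}\label{flat}
\sup_{B^-(y,a/2)}\big(|\nabla w|+|\pi|+a|\nabla\pi|\big)\le Ca^{-\frac n2}\big\||\nabla w|+|\pi|\big\|_{L^2(B^-(y,a))}.
\end{equation}
In particular, $P_i\le C_\e r^{-n/2}$. By this, \eqref{Pi} and the pigeonhole principle, there are a number $P\ge c_\e r^{\e-1}$ and a set $J\subset\{1,\dots,N\}$ with $M\ge c_\e N|\log r|^{-2}$ elements such that
$$P\le P_i\le(1+|\log r|^{-1})P\qquad\text{for } i\in J.$$
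For small $r$ we then have
\begin{equation}\label{power}
P^2Mr^n\ge r^{3\e}.
\end{equation}
Define
$$
h=\tau^2r,\qquad s=M^{1/n}h,\qquad\Delta_i=\Delta(y_i,h)\ \ (i\in J),\qquad\Delta_0=\Delta(y_0,s).
$$
Note that $s\le\tau^2r^{2/n}$.

Let $f=\phi^0e_n-\partial_zu^0$, evaluated at $z=0^-$. We apply \eqref{flat} to $u^*$ and to $u^0-u^*$ in the disjoint half-balls $B^-(y_i,\beta r)$. By \eqref{thick},
$$
\sum_{i\in J}\sup_{\Delta_i}|f-P_ie_n|^2\le C_\e r^{-n}\big\{\tau^2+(h/r)^2\big\}\le C_\e r^{4\e-n}.
$$
We also apply \eqref{flat} to $u^0$ in $B^-(y_0,\beta)$. Using \eqref{power} and the choice of $J$, we obtain
\begin{equation}\label{traction}
\sum_{i\in J}\sup_{\Delta_i}|f-Pe_n|^2=o(P^2M),\qquad\sup_{\Delta_0}|f|\le C_\e=o(P).
\end{equation}

Now let
$$
K_*=\partial\cO\setminus\Big(\Delta_0\cup\bigcup_{i\in J}\Delta_i\Big),\qquad u=U^{K_*}_{e_n}.
$$
Since $K_*\subset\cO$, the field $u^1=u-u^0$ lies in $V(K_*)$. Let $\varphi\in C^\infty_{0,\sigma}(\R^n\setminus K_*)$. Its total flux into $\cO$ is zero, so
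$$
\cQ(\varphi):=\sum_{i\in J}\int_{\Delta_i}\varphi_n=-\int_{\Delta_0}\varphi_n .
$$
Integration by parts in $\R^n\setminus\cO$ gives
\begin{equation}\label{u1}
\langle u^1,\varphi\rangle=-\langle u^0,\varphi\rangle=\sum_{i\in J\cup\{0\}}\int_{\Delta_i}f\cdot\varphi=P\cQ(\varphi)+\mathcal E(\varphi),
\end{equation}
where $\mathcal E(\varphi)=\sum_{i\in J}\int_{\Delta_i}(f-Pe_n)\cdot\varphi+\int_{\Delta_0}f\cdot\varphi$. If $\Delta(y,a)$ is one of the holes, then $\varphi$ vanishes on $\Delta(y,2a)\setminus\Delta(y,a)$. The trace and Poincar\'e inequalities therefore give
$$\int_{\Delta(y,a)}|\varphi|\le Ca^{\frac n2}\|\nabla\varphi\|_{L^2(B^-(y,2a))}.$$
By \eqref{traction} and the identity $Mh^n=s^n$, the norms of $\cQ$ and $\mathcal E$ on $V(K_*)$ satisfy
\begin{equation}\label{norms}
\|\cQ\|\le Cs^{\frac n2},\qquad\|\mathcal E\|=o(Ps^{\frac n2}).
\end{equation}

\medskip
Step 4. We show that
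\begin{equation}\label{Q-low}
\|\cQ\|\ge cs^{\frac n2}.
\end{equation}

Fix $\chi\in C_0^\infty(\Delta(0,1/2))$ with integral $1$. For $a>0$, put $b=b(z)=(a^2+z^2)^{1/2}$ and
$$
W_a(y,z)=b^{1-n}\chi(y/b)\Big(\frac{b'}{b}\,y,\ 1\Big).
$$
This field is divergence-free and has flux $1$ through each horizontal hyperplane. Also $|W_a|+b|\nabla W_a|\le Cb^{1-n}$. Let $\zeta$ be a smooth even function with $\zeta=1$ on $[0,1/7]$ and $\zeta=0$ on $[1/5,\infty)$. Set
$$
w^1=\frac1M\sum_{i\in J}\zeta\Big(\frac z{\tau\beta r}\Big)W_h(y-y_i,z)-\zeta\Big(\frac z{\tau\beta}\Big)W_s(y-y_0,z).
$$
For small $r$ we have $h\ll\tau\beta r$ and $s\ll\tau\beta$, and the summands have disjoint compact supports in $\R^n\setminus K_*$. Moreover, $\cQ(w^1)=1$ and
$$
\|\nabla w^1\|_2^2\le Cs^{-n},\qquad\|\dv w^1\|_2^2\le C_\e\tau^{-n}\big(M^{-1}r^{-n}+1\big)\le C_\e\tau^ns^{-n}.
$$
The function $\dv w^1$ is supported in the union of the set
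$$
G=\bigcup_{y\in\Gamma}\Delta\big(y,\tfrac12\beta\ell(y)\big)\times\big(\tfrac18\tau\beta\ell(y),\tfrac14\tau\beta\ell(y)\big)
$$
and its mirror image in $\{z=0\}$. It has mean zero on each of the two. The closure of $G$ lies in the interior of $\cO$.

On the path in $\Gamma$ from any point to the root, $\ell$ grows at least proportionally to arclength. Hence the image of $G$ under $(y,z)\mapsto(y,z/\tau)$ is a John domain, with a constant depending only on $n$ and $\beta$. It follows that \eqref{Bog} holds in $G$, and in its mirror image, with constant $C_\e/\tau$. We obtain a field $w^2$, supported in the closures of these two sets, with
$$\dv w^2=\dv w^1,\qquad\|\nabla w^2\|_2^2\le C_\e\tau^{n-2}s^{-n}=o(s^{-n}).$$
The field $w=w^1-w^2$ is divergence-free and has compact support in $\R^n\setminus K_*$, so it lies in $V(K_*)$. Since $\cQ(w)=1$ and $\|\nabla w\|_2\le Cs^{-n/2}$, we have proved \eqref{Q-low}.

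\medskip
Step 5. Conclusion.

Let $q\in V(K_*)$ represent the functional $\cQ$. By \eqref{u1}, \eqref{norms} and \eqref{Q-low}, for small $r$,
$$
\|\nabla u^1\|_2\le CPs^{\frac n2},\qquad-\int_{\Delta_0}u^1_n=\langle u^1,q\rangle\ge P\|\cQ\|^2-\|\mathcal E\|\,\|\cQ\|\ge cPs^n .
$$
For $a>0$, the Cauchy--Schwarz inequality gives
$$
\int_{\Delta_0}|u^1(y,-as)-u^1(y,0)|\,dy\le C(as^n)^{\frac12}\|\nabla u^1\|_2\le Ca^{\frac12}Ps^n .
$$
Thus, for a small $a=a(n)$, there is a point $x_*\in\Delta_0\times\{-as\}$ with $|u^1(x_*)|\ge cPs$. By \eqref{flat}, $|u^0(x_*)|\le C_\e s=o(Ps)$. Using \eqref{power} and $r\ge s^{n/2}$, we conclude that
$$
|u(x_*)|\ge cPs=cs^{1-\frac n2}\tau^n(P^2Mr^n)^{\frac12}\ge cs^{1-\frac n2+n(n+1)\e}.
$$

The ball $B(x_*,as)$ does not meet $K_*$, and $\R^n\setminus K_*$ is connected. Choose smooth compact sets $K_j$, with connected complements, that decrease to $K_*$. The spaces $V(K_j)$ increase and their union is dense in $V(K_*)$. Hence $U^{K_j}_{e_n}\to u$ in energy, and therefore uniformly near $x_*$. We take $j$ large, move $x_*$ to the origin, and dilate by a factor depending only on $n$. This gives \eqref{ob}, with $cs$ in place of $s$ and $2n(n+1)\e$ in place of $\e$.
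\end{proof}

\section{Self-similar solutions}\label{sec-ss}

Fields are now complex-valued. For a similarity $S=\gamma O$, where $0<\gamma<1$ and $O$ is orthogonal, we write
$$Tu(x)=O^{-1}u(Sx).$$
The operator $T$ takes Stokes flows to Stokes flows.

\begin{lemma}\label{lem-ss}
Let $n\ge3$ and $0<\nu<\frac{n-2}2$. There are $s<1/10$ and $K$ as in Theorem \ref{thm-ob}, and a similarity $S=\gamma O$ with $\gamma<s/10$, with the following property. Let
$$\omega=\R^n\setminus\Big(\{0\}\cup\bigcup_{j\in\mathbb Z}S^jK\Big).$$
Then there is a nonzero $u_\infty\in H^1(B_5)$ that vanishes outside $\omega$, is a Stokes flow in $\omega\cap B_5$, and satisfies $Tu_\infty=\mu u_\infty$ for some $\mu$ with $|\mu|>\gamma^{-\nu}$.
\end{lemma}

\begin{proof}
Let $\e$ be small, and take $s$ and $K$ from Theorem \ref{thm-ob}, with $s$ small in terms of $\e$. The constants below depend only on $n$. Write $U_e=U^K_e$, extended linearly to $e\in\C^n$. The real matrix $e\mapsto U_e(0)$ has a polar decomposition $O\mathbf B$, where $\mathbf B$ is symmetric and nonnegative. The largest eigenvalue of $\mathbf B$ is $\mu_0\ge s^{1-n/2+\e}$. Put
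$$
\Lambda=s^{-2\e},\qquad\rho=\Lambda^n,\qquad\gamma=\frac s{\Lambda\rho},\qquad S=\gamma O .
$$
Then $B_\rho\setminus\omega\subset K\cup B_\gamma$. Since $\|\nabla U_e\|_2\le C|e|$, interior and exterior estimates give
\begin{equation}\label{U-est}
\begin{aligned}
|U_e|+s|\nabla U_e|&\le Cs^{1-\frac n2}|e|&&\text{in }B_{s/2},\\
|U_e-e|+|x||\nabla U_e|&\le C|x|^{2-n}|e|&&\text{for }|x|\ge2 .
\end{aligned}
\end{equation}

Let $Y$ be the space of divergence-free fields in $H^1(B_\rho)$, with $\|f\|_Y^2=\fint_{B_\rho}(|f|^2+\rho^2|\nabla f|^2)$. For $f\in Y$, let $\mathcal Gf$ minimize the Dirichlet integral among the fields in $Y$ that equal $f$ on $\partial B_\rho$ and vanish outside $\omega$. Let $h$ be the Stokes flow in the whole of $B_\rho$ with the same boundary values, and put $\pi f=h(0)$. Then $\pi$ is a projection of $Y$ onto the constant fields, with norm at most $C$. We claim that
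\begin{equation}\label{close}
\|T\mathcal G-\mathbf B\pi\|_{Y\to Y}\le Cs^{1-\frac n2}\Lambda^{-1}\le Cs^\e\mu_0 .
\end{equation}

For a divergence-free field $w$ on $B_{2a}$, let $\cC_aw$ be obtained by cutting $w$ off in $B_{2a}\setminus B_a$ and correcting the divergence there by \eqref{Bog}. Thus $\cC_aw\in H^1_0(B_{2a})$ is divergence-free and equals $w$ on $B_a$. On the shell, the $L^2$ norm of its gradient is at most $C$ times that of $|\nabla w|+|w|/a$.

Let $\|f\|_Y=1$ and $e=h(0)$. Then $|e|\le C$, and $|\nabla h|\le C/\rho$ on $B_2$. The field
$$
\widetilde U=h-\cC_1(h-e)+\cC_{\rho/2}(U_e-e)-\cC_\gamma U_e
$$
equals $f$ on $\partial B_\rho$. On $B_1$ it equals $U_e-\cC_\gamma U_e$, so it vanishes on $K\cup B_\gamma$. By \eqref{U-est},
$$
\|\nabla(\widetilde U-h-U_e)\|_{L^2(B_\rho)}\le C\big\{\rho^{-1}+\rho^{1-\frac n2}+(\gamma/s)^{\frac n2-1}\big\}\le C\rho^{-\frac12}.
$$
The difference $\mathcal Gf-\widetilde U$ is orthogonal in energy to each of $\mathcal Gf$, $h$ and $U_e$. Hence $\|\nabla(\mathcal Gf-\widetilde U)\|_2\le C\rho^{-1/2}$. It follows that $\mathcal Gf=U_e+w$ on $B_1$, where $w=\mathcal Gf-\widetilde U-\cC_\gamma U_e$ lies in $H^1_0(B_\rho)$ and $\|\nabla w\|_2\le C\rho^{-1/2}$. Since $\gamma\rho=s/\Lambda$, Sobolev's inequality and \eqref{U-est} give
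$$
\|Tw\|_Y\le C(s/\Lambda)^{1-\frac n2}\rho^{-\frac12}=Cs^{1-\frac n2}\Lambda^{-1},\qquad\|TU_e-\mathbf Be\|_Y\le Cs^{1-\frac n2}\Lambda^{-1}.
$$
This proves \eqref{close}.

The resolvent of $\mathbf B\pi$ is $(z-\mathbf B)^{-1}\pi+z^{-1}(I-\pi)$. As $\mathbf B$ is symmetric and has at most $n$ eigenvalues, there is a circle centered at $\mu_0$, of radius at most $\mu_0/2$, on which this resolvent has norm at most $C/\mu_0$. By \eqref{close}, the circle lies in the resolvent set of every operator on the segment from $\mathbf B\pi$ to $T\mathcal G$. The corresponding Riesz projections therefore have the same finite positive rank. Hence $T\mathcal Gu_\infty=\mu u_\infty$ for some $u_\infty\ne0$ and $|\mu|\ge\mu_0/2$.

Because $S\omega=\omega$, every field in the range of $T\mathcal G$ vanishes outside $\omega$ and is itself a minimizer. So $\mathcal Gu_\infty=u_\infty$ and $Tu_\infty=\mu u_\infty$. Finally, $\gamma=s^{1+2(n+1)\e}$, and thus $|\mu|>\gamma^{-\nu}$ when $\e$ and $s$ are small.
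\end{proof}

We now pass to $\R^d$ with $d=n+1$, and write $x=(x',x_d)$. We extend $O$ to $\R^d$ by $Oe_d=e_d$, and again put $S=\gamma O$. Let
$$Q=\{|x'|<5,\ |x_d|<3\},\qquad\HH_\psi=\{x_d>\psi(x')\}.$$
For an open set $D$ with $SD=D$, let $X(D)$ be the closed subspace of $H^1(Q;\C^d)$ consisting of the fields that vanish a.e.\ outside $D$ and are Stokes flows in $D\cap Q$. It is invariant under $T$.

\begin{thm}\label{thm-ss}
Let $d\ge4$ and $0<\nu<\frac{d-3}2$. There are a Lipschitz function $\psi$ and a similarity $S=\gamma O$ with $S\HH_\psi=\HH_\psi$ such that $T$ is compact on $X(\HH_\psi)$ and has an eigenvalue of modulus greater than $\gamma^{-\nu}$.
\end{thm}

\begin{proof}
Take $K$, $S$, $\omega$, $u_\infty$ and $\mu$ from Lemma \ref{lem-ss} with $n=d-1$. Constants may now depend on these objects. There are four steps.

\medskip
Step 1. The domains.

Let $\varrho$ be the signed distance to $\partial K$, negative inside $K$, and let $K_a=\{\varrho\le a\}$. Fix $a_0>0$ so small that the sets $K_a$, $|a|\le a_0$, form a smooth family in $\{s<|x'|<1\}$ with connected complements. On the shell $Z=\{2\gamma\le|x'|\le2\}$ we define $\psi_1$ as follows. For $|x'|\ge3\gamma$, let
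$$\psi_1=\max\{-1,\min\{1,-\varrho/a_0\}\}.$$
For $2\gamma\le|x'|\le3\gamma$, let $\psi_1$ decrease linearly in $|x'|$ from $-\gamma$ to $-1$. The rule $\psi_1(Sx')=\gamma\psi_1(x')$ extends $\psi_1$ to a Lipschitz function on $\R^n$, and $\{\psi_1<0\}=\omega$. Set
$$
D_H=\HH_{H\psi_1}\quad(3<H<\infty),\qquad D_\infty=\omega\times\R,\qquad X_H=X(D_H).
$$
We regard $u_\infty$ as the element $(u_\infty(x'),0)$ of $X_\infty$. A compact subset of $\{\psi_1<0\}\times\R$ lies in $D_H$ for large $H$, while a compact subset of $\{\psi_1>0\}\times\R$ lies outside $D_H$ for large $H$. Hence any weak limit of elements of $X_H$, as $H\to\infty$, belongs to $X_\infty$.

\medskip
Step 2. We show that, uniformly for $3<H\le\infty$,
\begin{equation}\label{LY}
\|Tu\|_{H^1(Q)}^2\le C\|u\|_{H^1(Q)}\|u\|_{L^2(Q)}\qquad\text{for }u\in X_H .
\end{equation}
In particular, $T$ is compact on each $X_H$.

The horizontal sections of $D_H$ are sets of the form $\omega_c=\{\psi_1<c\}$, and they increase with the height. Suppose that $\omega_c$ meets $Z$, so that $c>-1$. Within $\{\gamma<|x'|<5\}$, the complement of $\omega_c$ consists of at most two pieces: a set $K_a$ with $|a|\le a_0$, and a set $\{|x'|\le b\}$ with $2\gamma\le b\le3\gamma$. These configurations are uniformly smooth and have connected complements. So each point of $\omega_c\cap Z$ can be joined to the sphere $|x'|=4$ by a curve of bounded length whose distance to $\partial\omega_c$, after arclength $l$, is at least $c_1l$. That sphere lies in the next shell $S^{-1}Z$, at distance at least $1$ from $\partial\omega_c$. We rescale and join such curves, whose lengths are dominated by a geometric series. This shows that, for every $c$, each point $x'\in\omega_c$ with $|x'|\le2$ is joined to $\{|x'|=4\}$ by a curve $y(l)$ in $\{|x'|\le4\}$, of length at most $C_1$, with $\dist(y(l),\partial\omega_c)\ge c_2l$.

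Let $Q'=\{|x'|<1,\ |x_d|<1\}$. For $x\in D_H\cap Q'$, take such a curve in the section through $x$, and lift it to $\tilde y(l)=(y(l),x_d+l/C_1)$. Since the sections increase with the height, $D_H\cap Q$ contains the balls
$$B\big(\tilde y(l),\,c_3(l+\min\{1,\dist(x,\partial D_H)\})\big).$$
Let $D'$ be the union of all these balls and the set $Q\cap\{|x'|>3\}$. Then $D_H\cap Q'\subset D'\subset D_H\cap Q$. Moreover, $D'$ is a John domain with a constant independent of $H$: from a point in one of the balls, go to its center and then follow $\tilde y$.

Take $\eta\in C_0^\infty(Q')$ with $\eta\ge0$ and $\eta=1$ on $SQ$. For $u\in X_H$ we have $\eta u\in H^1_0(D')$. (When $H=\infty$, the boundary is smooth away from the axis $x'=0$, which has zero capacity.) By \eqref{Bog} there is $w\in H^1_0(D')$ with $\dv w=u\cdot\nabla\eta$ and $\|\nabla w\|_2\le C\|u\|_{L^2(Q)}$. Testing the equation with the conjugate of $\eta u-w$, we obtain $\int\eta|\nabla u|^2\le C\|\nabla u\|_{L^2(Q)}\|u\|_{L^2(Q)}$. This gives \eqref{LY}.

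\medskip
Step 3. There are $u_H\in X_H$ that converge weakly to $u_\infty$ in $H^1(Q)$ as $H\to\infty$.

The curves of Step 2 show that $\omega\cap B_5$, and hence $D_\infty\cap Q$, is a John domain. So $\cC_2u_\infty$ is a limit in $H^1$ of fields in $C^\infty_{0,\sigma}(\omega\cap B_5)$. Adding $u_\infty-\cC_2u_\infty$, we obtain divergence-free fields $v_H$, independent of $x_d$, that vanish on $Q\setminus D_H$ and converge to $u_\infty$ in $H^1(Q)$. Let $w_H$ be the projection of $v_H$, with respect to the Dirichlet form, onto the closure of $C^\infty_{0,\sigma}(D_H\cap Q)$. Then $u_H=v_H-w_H$ belongs to $X_H$ and is bounded in $H^1(Q)$. Any weak limit $w$ of $w_H$ lies in $X_\infty\cap H^1_0(D_\infty\cap Q)$. As $D_\infty\cap Q$ is a John domain, $\bar w$ is an admissible test field for the equation of $w$. Thus $w=0$.

\medskip
Step 4. Persistence of the eigenvalue.

We follow a standard pattern in spectral perturbation theory (cf.\ \cite{KL}). Choose a closed disc $\mathbb D\subset\{|z|>\gamma^{-\nu}\}$, centered at $\mu$, whose boundary contains no eigenvalue of $T$ on $X_\infty$. We claim that for large $H$,
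\begin{equation}\label{circle}
\|u\|_{H^1(Q)}\le C\|(T-z)u\|_{H^1(Q)}\qquad\text{for }u\in X_H,\ z\in\partial\mathbb D.
\end{equation}
If not, there are $H_k\to\infty$, points $z_k\to z$ on $\partial\mathbb D$, and unit vectors $f_k\in X_{H_k}$ with $(T-z_k)f_k\to0$. A weak limit $f$ of $f_k$ lies in $X_\infty$ and satisfies $Tf=zf$, so $f=0$. Then $f_k\to0$ in $L^2(Q)$, and $Tf_k\to0$ in $H^1(Q)$ by \eqref{LY}. This forces $z_kf_k\to0$ in $H^1(Q)$, which is impossible.

Suppose that, for all large $H$, the operator $T$ has no eigenvalue in $\mathbb D$ on $X_H$. Its resolvent is then analytic on $\mathbb D$, and by the maximum principle \eqref{circle} holds at $z=\mu$ as well. By Step 3, $(T-\mu)u_H\to0$ weakly. Hence $(T-\mu)Tu_H\to0$ strongly, by \eqref{LY}. It follows that $Tu_H\to0$, and so $\mu u_\infty=0$. This contradiction proves the theorem, with $\psi=H\psi_1$ for some finite $H$.
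\end{proof}

\section{Proof of Theorem \ref{main-2}}

Let $p^*=\max\{p,p'\}$. Steps 1 and 2 treat the case $p^*>\frac{2d}{d-3}$, that is, $p>\frac{2d}{d-3}$ or $p<\frac{2d}{d+3}$. Step 3 treats the remaining exponents.

\medskip
Step 1. The stationary problem.

Choose $\nu<\frac{d-3}2$ and $q$ with $2<d/\nu<q<p^*$. Take $\psi$ and $S$ from Theorem \ref{thm-ss}, together with a nonzero $u\in X=X(\HH_\psi)$ such that $Tu=\mu u$ and $|\mu|>\gamma^{-\nu}>\gamma^{-d/q}$. The relation $Tu=\mu u$ extends $u$ to a field in $H^1_{\rm loc}(\R^d)$ that is a Stokes flow in $\HH_\psi$ and vanishes elsewhere. For $L>3+\max_{|x'|\le7}|\psi|$, define the Lipschitz domains
$$
\Omega=\{|x'|<7,\ \psi(x')<x_d<L+2\},\qquad D=\{|x'|<5,\ \psi(x')<x_d<L\}.
$$
Note that $\HH_\psi\cap Q\subset D$. Let $A$ be the Stokes operator in $L^2_\sigma(\Omega)$, and let $V$ be the space of divergence-free fields in $H^1_0(\Omega)$, with the Dirichlet inner product. Using a cut-off function and \eqref{Bog} in $\Omega\setminus\overline D$, we find $v\in V$ with $v=u$ in $D$.

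We claim that $v$ lies in the closure in $V$ of
$$\mathcal W=\{A^{-1}f:\ f\in C^\infty_{0,\sigma}(\Omega\setminus\overline D)\}.$$
Indeed, if $\varphi\in V$ is orthogonal to $\mathcal W$, then $\varphi$ is a gradient in $\Omega\setminus\overline D$. Its zero extension is curl-free and divergence-free in $\R^d\setminus\overline D$. It is therefore harmonic in that set, and so it vanishes there. Consequently $\int\nabla v:\nabla\bar\varphi=\int\nabla u:\nabla\bar\varphi=0$, which proves the claim.

For the same reason, $u$ is not a gradient in $\HH_\psi\cap Q$; otherwise it would be harmonic in $Q$ and zero on an open subset. So there is $g\in C^\infty_{0,\sigma}(\HH_\psi\cap Q)$ with $\int u\cdot g\ne0$. Let $\Pi$ be the Riesz projection of $T$ on $X$ at $\mu$. The elements of $\mathcal W$ restrict to elements of $X$, and $\Pi u=u$. By the claim, there is $w=A^{-1}f\in\mathcal W$ with $\int\Pi w\cdot g\ne0$.

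It follows that the meromorphic function $z\mapsto\int(z-T)^{-1}w\cdot g$ has a pole at $\mu$. For large $|z|$ it equals
$$
\sum_{j\ge0}z^{-j-1}\int T^jw\cdot g=\sum_{j\ge0}z^{-j-1}\int w\cdot g_j,\qquad g_j(x)=\gamma^{-jd}O^jg(S^{-j}x).
$$
Since $|\mu|>\gamma^{-d/q}$, we conclude that
\begin{equation}\label{blow}
\sup_{j\ge0}\ \gamma^{jd/q}\Big|\int_\Omega A^{-1}f\cdot g_j\Big|=\infty .
\end{equation}
Observe that $g_j\in C^\infty_{0,\sigma}(\Omega)$ and $\|g_j\|_{a'}=\gamma^{-jd/a}\|g\|_{a'}$ for $1\le a\le\infty$. Thus \eqref{blow} shows that $A^{-1}f\notin L^q(\Omega)$. This proves the last assertion of the theorem.

\medskip
Step 2. The resolvent problem.

Assume that \eqref{est} holds in $\Omega$ for all $\lambda\in\Sigma_\theta$ and $F\in C^\infty_{0,\sigma}(\Omega)$. The contour integral for the semigroup then gives $\|e^{-tA}F\|_p\le C\|F\|_p$ for these $F$ and all $t>0$. We apply this to $f$ if $p>2$, and to $g_j$ if $p<2$. Since $e^{-tA}$ is symmetric, in both cases
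$$
\Big|\int e^{-tA}f\cdot g_j\Big|\le C\gamma^{-jd/p^*}.
$$
By the $L^2$ theory, the same quantity is at most $Ce^{-ct}\gamma^{-jd/2}$. As $2<q<p^*$, a geometric mean of the two bounds is $Ce^{-c't}\gamma^{-jd/q}$ with $c'>0$. Integration over $0<t<\infty$ now contradicts \eqref{blow}.

\medskip
Step 3. The case $4\le d\le8$ and $1<p<3/2$.

This case is stated in \cite[Theorem C.2]{Shen26}. We give the passage from $\R^3$ to $\R^d$, which follows the proof of \cite[Theorem C.1]{Shen26}. Since $\frac{2d}{d-3}>3$, we can choose $q\in[p,3/2)$ with $q'<\frac{2d}{d-3}$. By \cite[Appendix C]{Shen26}, there is a bounded Lipschitz domain $\Omega_3\subset\R^3$ that carries a nonzero field in $L^q_\sigma\cap\nabla W^{1,q}$. Its trivial extension $F$ to $\Omega=\Omega_3\times(0,1)^{d-3}$ has the same property.

Let $\lambda>0$ and $g\in C_0^\infty(\Omega;\C^d)$. By Lemma \ref{lem-loc}, $R_\lambda g\in L^{q'}_\sigma(\Omega)$, so $\int F\cdot R_\lambda g=0$. Choose $f_j\in C^\infty_{0,\sigma}(\Omega)$ with $f_j\to F$ in $L^q$. Then
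$$
\int R_\lambda f_j\cdot g=\int(f_j-F)\cdot R_\lambda g=\lim_{k\to\infty}\int R_\lambda(f_j-f_k)\cdot g .
$$
If \eqref{est} were true, we would get $\|\lambda R_\lambda f_j\|_p\le C\|f_j-F\|_p$. As $\lambda\to\infty$, we have $\lambda R_\lambda f_j\to f_j$ in $L^2$, and thus $\|f_j\|_p\le C\|f_j-F\|_p$. Letting $j\to\infty$ gives $F=0$, a contradiction. \qed

\begin{remark}\label{re-D}
Let $d\ge4$ and $q>\frac{2d}{d-3}$, and take $\Omega$ and $f$ as in Step 1. Subtract from $A^{-1}f$ the Stokes volume potential of $f$, which is smooth in $\R^d$. We obtain a Stokes flow $w\in H^1(\Omega)\setminus L^q(\Omega)$ whose boundary values are those of a smooth field. Hence the maximum principle $\|w\|_{L^\infty(\Omega)}\le C\|w\|_{L^\infty(\partial\Omega)}$ fails. Moreover, the $L^p(\partial\Omega)$ norm of the nontangential maximal function controls the norm in $L^{pd/(d-1)}(\Omega)$. So the known range $2-\e<p<\frac{2(d-1)}{d-3}+\e$ for the $L^p$ Dirichlet problem for the Stokes equations \cite{Kilty} cannot be extended at its upper end.
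\end{remark}

\end{document}
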